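\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fw}{\mathfrak w}
\newcommand{\sM}{\mathsf M}
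\newcommand{\sg}{\mathsf g}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Total curvature and the top singular stratum]{Total Curvature and the Top Singular Stratum of Noncollapsed Spaces with Ricci Curvature Bounded Below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study manifolds with $\Ric\ge-(n-1)$ and $\Vol(B_1(p))\ge v_0>0$, together with their Gromov--Hausdorff limits. Cheeger, Jiang and Naber bounded the $(n-2)$-dimensional size of the quantitative singular set $S^{n-2}_\epsilon$ by a constant whose dependence on $\epsilon$ is not controlled. We show that $\cH^{n-2}(S^{n-2}_\epsilon)\le C(n,v_0)\epsilon^{-1}$, and that this measure is even integrable in $\epsilon$. We also show that the $r$-tube around the points where the $r$-ball has volume deficit at least $\epsilon$ has volume at most $C(n,v_0)\epsilon^{-1}r^2$, which is optimal.

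These estimates come with a proof, in all dimensions, of the noncollapsed form of Yau's conjecture: $\int_{B_1(p)}|\Ric|\le C(n,v_0)$. The main tool is an approximate conservation law for the heat flow of the Gram matrix of a harmonic chart. Its error is small on two-dimensional geometries and is controlled by entropy pinching.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Throughout, $(M^n,g,p)$ is complete, $n\ge3$, and $R$ is the scalar curvature. We are interested in manifolds satisfying
\begin{equation}\label{e:hyp}
\Ric\ge-(n-1),\qquad \Vol(B_1(p))\ge v_0>0,
\end{equation}
and in their pointed Gromov--Hausdorff limits $(X,d,p)$, on which $\Vol=\cH^n$.

\subsection{The quantitative stratification}
A ball $B_s(x)$ is $(k,\epsilon)$-symmetric if it is $\epsilon s$-close to the ball about a vertex in some cone $\R^k\times C(Z)$. The set $S^k_{\epsilon,r}$ consists of the $x\in B_1(p)$ for which no $B_s(x)$ with $r\le s<1$ is $(k+1,\epsilon)$-symmetric, and $S^k_\epsilon=\bigcap_rS^k_{\epsilon,r}$. Cheeger, Jiang and Naber \cite[Theorems 1.7, 1.9]{CJN} proved that $S^k_\epsilon$ is $k$-rectifiable and that
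\begin{equation}\label{e:cjn}
\Vol\big(B_r(S^k_{\epsilon,r})\cap B_1(p)\big)\le C(n,v_0,\epsilon)\,r^{n-k},\qquad \cH^k(S^k_\epsilon)\le C(n,v_0,\epsilon).
\end{equation}
The whole singular set is the top stratum $k=n-2$, and its measure can be infinite. So the constants in \eqref{e:cjn} must blow up as $\epsilon\to0$. The proof of \eqref{e:cjn} gives no rate.

\subsection{Main results}
The rate is governed by the total curvature. Our first result is Conjecture 2.18 of \cite{Na}, the noncollapsed form of a question of Yau.

\begin{theorem}[$L^1$ curvature bound]\label{t:L1}
If \eqref{e:hyp} holds, then $\int_{B_1(p)}|\Ric|\le C(n,v_0)$.
\end{theorem}

By scaling, if $\Ric\ge0$ and the volume growth is Euclidean, then $r^{2-n}\int_{B_r}R$ is bounded in terms of $n$ and the asymptotic volume ratio.

We will prove more. Define the \emph{volume deficit}, and the truncated maximal function of a measure or nonnegative function $\fm$, by
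\[
\cD(x,r)=\Big(1-\frac{\Vol(B_r(x))}{\Vol(B_r(0^n))}\Big)_+,\qquad \sM_r\fm(x)=\sup_{s\ge r}s^{-n}\fm(B_s(x)).
\]

\begin{theorem}[Dominating measure]\label{t:measure}
If \eqref{e:hyp} holds, there is a measure $\fm$ of total mass at most $C(n,v_0)$ such that $|\Ric|\,d\Vol\le\fm$ on $B_1(p)$ and
\begin{equation}\label{e:dom}
\cD(x,r)\le r^2\,\sM_r\fm(x)\qquad(x\in B_1(p),\ 0<r\le1).
\end{equation}
\end{theorem}

In a limit space put $\cD(x)=\lim_{r\to0}\cD(x,r)$. This number is positive exactly at the singular points.

\begin{theorem}[Size of the top stratum]\label{t:strata}
Let $X$ be a limit of manifolds satisfying \eqref{e:hyp}. With $C=C(n,v_0)$, for all $\epsilon,r\in(0,1]$:
\begin{enumerate}
\item $\Vol\big(B_r(\{x\in B_1(p):\cD(x,r)\ge\epsilon\})\big)\le C\epsilon^{-1}r^2$.
\item $\int_{B_1(p)}\cD(x)\,d\cH^{n-2}\le C$.
\item $\int_0^1\cH^{n-2}(S^{n-2}_s)\,ds\le C$. In particular, $\cH^{n-2}(S^{n-2}_\epsilon)\le C\epsilon^{-1}$.
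\end{enumerate}
\end{theorem}

Part (3) is the Dini estimate predicted in \cite[Section 2.3]{Na}. Part (2) says that the cone angle defects are integrable over the entire singular set.

\begin{remark}[Sharpness and scope]
Let $X$ be the product of $\R^{n-2}$ with the double of a regular $N$-gon of fixed diameter. There are $N$ singular planes with $\cD=2/N$, so the factor $\epsilon^{-1}r^2$ in (1) cannot be improved. Smoothing a cone shows that no $L^q$ bound with $q>1$ holds in Theorem \ref{t:L1}.

By Colding's theorem that almost maximal volume implies closeness to $\R^n$, part (1) contains the case $k=n-2$ of \eqref{e:cjn}. However, its linear dependence on $\epsilon$ refers to the volume deficit. We do not prove a linear bound for tubes around $S^{n-2}_{\epsilon,r}$ itself, and we have no new result for $k<n-2$.
\end{remark}

\subsection{Earlier work}
Under a lower sectional curvature bound, Theorem \ref{t:L1} is due to Petrunin \cite{Pe}, and quantitative strata were studied by Li and Naber \cite{LN}. Under \eqref{e:hyp}, $L^q$ bounds for $q<1$ were obtained by Jiang and Naber and by Cucinotta and Mondino; see \cite{Na,JL}. Without noncollapsing, Yau's conjecture is false \cite{HZ,Xu,Ch}.

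The closest result is that of Jiang and Liu \cite{JL}, who proved Theorem \ref{t:L1} for K\"ahler manifolds, after the polarized and almost Euclidean K\"ahler cases had been treated by Liu and Sz\'ekelyhidi \cite{LS}. Our global scheme is the one of \cite{JN} and \cite{JL}: decompose into necks and regular balls, and prove on the necks a bound which is linear in the entropy pinching. In \cite{JL} both local estimates come from the complex structure. The two Riemannian local estimates, Theorems \ref{t:regular} and \ref{t:neck}, are the contribution of this paper.

From \cite{CJN} we take the neck decomposition, the transformation theorem, sharp cone-splitting, and the idea of obtaining Hessian decay by subtracting a linear part. Other borrowed ideas are credited where they occur.

\subsection{The remainder of the paper}
Section \ref{s:reduction} states the two local results and deduces the main theorems from them. Section \ref{s:prelim} collects background, and Section \ref{s:outline} outlines the argument on regular balls. That argument occupies Sections \ref{s:gram}--\ref{s:pinch}. Necks are treated in Section \ref{s:neck}.

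\section{Proofs of the main theorems modulo two local results}\label{s:reduction}

\subsection{Regular balls}
A small constant $\delta=\delta(n)$ will be fixed in the course of the proofs.

\begin{definition}
Let $0<\kappa\le\delta$. The ball $B_1(p)$ is \emph{$\kappa$-regular} if $\Ric\ge-\kappa$, $\cD(p,20)\le\delta$, and there is a harmonic map $v:B_{20}(p)\to\R^n$ whose Gram matrix $G^{ij}=\langle\nabla v^i,\nabla v^j\rangle$ satisfies
\[
\int_{B_{20}(p)}\Big(|G-I|^2+\sum_i\big(|\nabla^2v^i|^2+\Ric(\nabla v^i,\nabla v^i)\big)\Big)\le\kappa .
\]
For other radii the notion is defined by rescaling.
\end{definition}

The property persists when $\kappa$ is increased up to $\delta$. By \cite{CC1}, $B_1(p)$ is $\delta$-regular if the lower Ricci bound is close enough to $0$ and $B_{40}(p)$ is close enough to a Euclidean ball.

\begin{theorem}[Regular balls]\label{t:regular}
If $B_1(p)$ is $\kappa$-regular, there is a function $m\ge0$ on $B_2(p)$ such that, with $C=C(n)$, we have $\int m\le C\kappa$, $|\Ric|\le Cm$, and
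\[
\cD(x,r)\le Cr^2\big(1+\sM_rm(x)\big)\qquad(x\in B_1(p),\ 0<r\le1).
\]
\end{theorem}

\subsection{Neck regions}
We use the Neck Structure and Neck Decomposition Theorems \cite[Theorems 2.9, 2.12]{CJN}, for $k=n-2$ and smooth $M$, in the following form.

\begin{theorem}[\cite{CJN}]\label{t:decomp}
Assume \eqref{e:hyp}. For $\eta>0$ and $\delta'\le\delta'(n,v_0,\eta)$,
\[
B_1(p)\subset\bigcup_a\big(\cN_a\cap B_{r_a}(x_a)\big)\cup\bigcup_bB_{r_b}(x_b),\qquad \sum_ar_a^{n-2}+\sum_br_b^{n-2}\le C(n,v_0,\eta,\delta'),
\]
where $r_a\le\delta'$, $r_b\le1$, each $B_{2r_b}(x_b)$ is $(n-1,2\eta)$-symmetric, and each
$\cN_a=B_{2r_a}(x_a)\setminus\bigcup_{z\in\cC_a}\overline B_{r_z}(z)$
is an $(n-2,\delta',\eta)$-neck region. The function $z\mapsto r_z$ is $\delta'$-Lipschitz on the set of centers $\cC_a$. The measure $\mu_a=\sum_{z\in\cC_a}r_z^{n-2}\delta_z$ satisfies
\begin{equation}\label{e:ahl}
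C(n)^{-1}s^{n-2}\le\mu_a(B_s(z))\le C(n)s^{n-2}\qquad(z\in\cC_a,\ s\ge r_z,\ B_{2s}(z)\subset B_{2r_a}(x_a)),
\end{equation}
and $\mu_a(B_{3r_a/2}(x_a))\le Cr_a^{n-2}$.
\end{theorem}

From the definition of a neck \cite[Definition 2.4]{CJN} we need only the following consequence. Let $y\in\cN_a\cap B_{r_a}(x_a)$, let $z$ be a nearest center, and let $d=d(y,z)$, so that $r_z<d\le r_a$.

\begin{itemize}
\item[$(*)$] If $\eta$ is fixed and $\delta'\to0$, then $(M,d^{-2}g,z)$ subconverges to $\R^{n-2}\times C(S^1_\beta)$, where the cone angle is $2\pi\beta$ and $\beta\ge\beta(n,v_0)>0$. Limits of centers lie on the axis. The limit of $y$ has distance at least $1/2$ from the axis.
\end{itemize}

Here (n2) and (n3) give the cone, with the centers as vertices, and (n4) gives the position of $y$. The cross-section is a circle because there are no singularities of codimension one \cite{CC2}.

In \eqref{e:theta} we define a scale invariant entropy $\theta_t(x)$. It is nondecreasing in $t$ and satisfies $0\le\theta_t(x)\le C(n,v_0)$ for $t\le2$ and $x\in B_4(p)$. Its \emph{pinching} is $\cE_t=\theta_{2t}-\theta_t$.

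\begin{theorem}[Linear estimate on necks]\label{t:neck}
There are $c,K,C$, depending on $n,v_0$, such that the following holds for $\delta'\le\delta'(n,v_0,\eta)$ and $y,z,d$ as above. The ball $B_{cd}(y)$ is $\delta$-regular. If $Kr_z\le d\le r_a/K$, then it is $\kappa$-regular for some
\[
\kappa\le C\Big(d^2+d^{2-n}\int_{B_d(z)}\cE_{d^2}\,d\mu_a\Big).
\]
\end{theorem}

\subsection{Proofs of the main theorems}
Theorem \ref{t:L1} is contained in Theorem \ref{t:measure}.

\begin{proof}[Proof of Theorem \ref{t:measure}]
Constants depend on $n,v_0$. Discard all balls which miss $B_1(p)$. By \cite{CC2}, we can fix $\eta$ so small that each $B_{r_b}(x_b)$ is covered by boundedly many balls $B_{s_i/2}(y_i)$, where $s_i=c(n)r_b$ and $B_{s_i}(y_i)$ is $\delta$-regular. Then fix $\delta'$.

Cover each $\cN_a\cap B_{r_a}(x_a)$ by balls $B_{s_i/2}(y_i)$ centered in it, with $s_i=cd_i$, $d_i=d(y_i,\cC_a)$, and with the $B_{s_i/10}(y_i)$ disjoint. Let $z_i$ be a center nearest to $y_i$. Every $B_{s_i}(y_i)$ is now $\kappa_i$-regular, where $\kappa_i$ is given by Theorem \ref{t:neck} when its last part applies, and $\kappa_i=\delta$ otherwise. We claim that
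\begin{equation}\label{e:sum}
\sum_i\kappa_is_i^{n-2}\le C.
\end{equation}

It suffices to bound the sum over one neck by $Cr_a^{n-2}$. Boundedly many indices have $d_i>r_a/K$. Among the others, each center $z$ equals $z_i$ for boundedly many $i$ with $d_i<Kr_z$, so these indices contribute at most $C\mu_a(B_{3r_a/2}(x_a))$. For the remaining indices, a given center lies in $B_{d_i}(z_i)$ for boundedly many $i$ in each dyadic range of $d_i$. The pinchings therefore telescope, and the contribution is at most
\[
C\sum s_i^n+C\int_{B_{3r_a/2}(x_a)}\theta_2\,d\mu_a\le Cr_a^{n-2}.
\]
This proves \eqref{e:sum}.

Let $m_i$ be given by Theorem \ref{t:regular}, rescaled so that $\int m_i\le C\kappa_is_i^{n-2}$. Let $\fm$ be a large multiple of
\[
\sum_im_i\,d\Vol+\sum_a\mu_a|_{B_{3r_a/2}(x_a)}+\sum_ar_a^{n-2}\delta_{x_a}+\sum_br_b^{n-2}\delta_{x_b}.
\]
Its mass is bounded and it dominates $|\Ric|$. It remains to check \eqref{e:dom}.

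Suppose first that $B_r(x)$ meets some $B_{s_i/2}(y_i)$ with $s_i\ge2r$. Then $\cD(x,r)\le Cr^2(s_i^{-2}+\sM_rm_i(x))$. Moreover $\fm(B_{Cs_i}(x))\ge s_i^{n-2}$. For a ball in a neck with $d_i\le r_a/K$ this follows from \eqref{e:ahl}, and otherwise from the atom at $x_a$ or $x_b$. Hence \eqref{e:dom} holds.

In the opposite case it suffices to show that $\fm(B_{Cr}(x))\ge C^{-1}r^{n-2}$, because $\cD\le1$. If $B_r(x)$ meets some $\cN_a\cap B_{r_a}(x_a)$ with $r_a/r$ large, then there is a center $z$ with $d(x,z)+r_z\le Cr$, and \eqref{e:ahl} applies. If not, then $B_r(x)\cap B_1(p)$ is covered by balls $B_{r_a}(x_a)$, $B_{r_b}(x_b)$ of radii at most $Cr$. This set has volume at least $C^{-1}r^n$, so the atoms of those balls supply the mass.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:strata}]
Take a weak limit of the measures of Theorem \ref{t:measure}. By volume convergence, \eqref{e:dom} holds on $X$ for a fixed multiple $\fm$ of the limit.

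If $\cD(x,r)\ge\epsilon$, then $\fm(B_s(x))\ge\epsilon s^n/(2r^2)$ for some $s\ge r$. Part (1) is trivial when $r^2\ge\epsilon$. Otherwise these radii $s$ are bounded, and (1) follows from the Vitali covering lemma.

Letting $r\to0$ in \eqref{e:dom} gives $\cD(x)\le\limsup_{s\to0}s^{2-n}\fm(B_s(x))$. By the standard density theorem, a Borel set $E$ on which this upper density is at least $\lambda$ satisfies $\lambda\cH^{n-2}(E)\le C\fm(E)$. Applying this to the sets $\{2^{-j-1}<\cD\le2^{-j}\}$ gives (2).

By \cite[Theorem 1.15]{CJN}, at $\cH^{n-2}$-a.e.\ $x$ the tangent cone is $\R^{n-2}\times C(S^1_\beta)$, with $\cD(x)=1-\beta$. Its unit ball is $C(1-\beta)$-close to the Euclidean one. Thus $\cD\ge s/C$ almost everywhere on $S^{n-2}_s$, and (3) follows from (2).
\end{proof}

\section{Preliminaries}\label{s:prelim}

In this section $\Ric\ge-\kappa$ with $0<\kappa\le n-1$, the unit balls considered have volume at least $v_0$, and constants depend on $n,v_0$. Put
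\[
\cQ(u,w)=\langle\nabla^2u,\nabla^2w\rangle+(\Ric+2\kappa g)(\nabla u,\nabla w),\qquad \cQ(u)=\cQ(u,u)\ge0,
\]
and $\cQ_*(h)=|\nabla^2h-g|^2+(\Ric+2\kappa g)(\nabla h,\nabla h)$.

\subsection{Standard estimates}
Let $P_t$ be the heat semigroup and $H_t$ its kernel. For $t\le4$ the Li--Yau estimates \cite{LY} and their consequences give
\begin{equation}\label{e:heat}
H_t\ge C^{-1}t^{-n/2}e^{-d^2/3t},\qquad H_t+\sqrt t\,|\nabla H_t|+t|\partial_tH_t|\le Ct^{-n/2}e^{-d^2/5t}.
\end{equation}
We use freely the following tools, most of which are reviewed in \cite[Section 4]{CJN}:
\begin{itemize}
\item the parabolic Harnack inequality and $|\nabla P_tF|\le e^{\kappa t}P_t|\nabla F|$;
\item interior bounds for solutions of the heat and Poisson equations, and for their gradients, in terms of $L^2$ norms;
\item the Poincar\'e inequalities, and cutoff functions with bounded gradient and Laplacian;
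\item convergence of heat kernels, and local $W^{1,2}$ convergence of solutions of Poisson equations, under Gromov--Hausdorff convergence.
\end{itemize}

Bochner's formula for a $1$-form $\zeta$, applied with a cutoff, gives
\begin{equation}\label{e:boch}
\int_{B_1}|\nabla\zeta|^2+(\Ric+2\kappa g)(\zeta,\zeta)\le C\int_{B_2}|\zeta|^2+|d\zeta|^2+|d^*\zeta|^2.
\end{equation}
Suppose that $\Delta\tilde F=\lambda$ is constant on $B_2$ and $\tilde F-F\in W^{1,2}_0(B_2)$. The energy estimate and \eqref{e:boch} yield
\begin{equation}\label{e:repl}
\|\tilde F-F\|^2_{W^{1,2}(B_2)}+\int_{B_1}\cQ(\tilde F-F)\le C\int_{B_2}|\Delta F-\lambda|^2.
\end{equation}

\subsection{The pointed entropy}
Write $H_t(x,\cdot)=(4\pi t)^{-n/2}e^{-f_t}$ and define
\begin{equation}\label{e:theta}
N_t(x)=\int f_tH_t-\frac n2,\qquad \theta_t(x)=\int_0^t\Big(\int\cQ_*(2sf_s)\,H_s\Big)\frac{ds}{2s}.
\end{equation}
Ni's formula \cite{Ni} states that
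\[
(tN_t)''=-2t\int\big(|\nabla^2f_t-g/2t|^2+\Ric(\nabla f_t,\nabla f_t)\big)H_t ,
\]
and $N_t$, $(tN_t)'$ tend to $0$ with $t$. On a noncompact manifold one integrates its pointwise form against cutoffs and uses \eqref{e:heat}. Since $t\int|\nabla f_t|^2H_t\le C$, we get $\theta_t\le-(tN_t)'+C\kappa t$. Integrating and using the monotonicity of $\theta$,
\begin{equation}\label{e:thN}
\theta_t\le-2N_{2t}+C\kappa t\le C\qquad(t\le2).
\end{equation}

We also have
\begin{equation}\label{e:DN}
\cD(x,\sqrt t)\le-CN_t(x)+C'\kappa t .
\end{equation}
Indeed, Laplacian comparison gives $\int d_x^2H_t\le2nt+C\kappa t^2$. By Jensen's inequality,
\[
N_t(x)\le\log\int(4\pi t)^{-n/2}e^{-d_x^2/4t}+C\kappa t .
\]
By Bishop--Gromov, the last integral is at most $1-c\,\cD(x,\sqrt t)+C\kappa t$.

\subsection{Cone functions}
The following is a version of \cite[Theorem 6.3]{CJN}.

\begin{lemma}\label{l:cone}
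There is a function $h_z$ on $B_{20}(z)$ with $\Delta h_z=n$ and $\int_{B_{20}(z)}\cQ_*(h_z)\le C\cE_1(z)$. It can be chosen so that $h_z\to d_z^2/2$, locally uniformly and in $W^{1,2}_{\rm loc}$, along any sequence for which $\kappa\to0$, $\cE_1(z)\to0$, and $(M,z)$ converges to a cone with its vertex.
\end{lemma}

\begin{proof}
By \eqref{e:theta} and \eqref{e:heat}, there is $s\in[1,2]$ such that $F=2s(f_s-f_s(z))$ satisfies $\int_{B_{50}}\cQ_*(F)\le C\cE_1(z)$. Apply \eqref{e:repl} on $B_{50}$ with $\lambda=n$. The heat kernel at the vertex of a cone is a multiple of the Gaussian, so $F\to d_z^2/2$.
\end{proof}

\subsection{The transformation theorem}
Let $B_1(p)$ be $\kappa$-regular. From now on, $\eps$ denotes a positive quantity which tends to $0$ with $\delta$. The map $v$ is an $(n,\eps)$-splitting map on $B_{19}(p)$; see \cite{CC1,CN}. By \cite[Proposition 7.7 and the proof of Theorem 7.10]{CJN}, it is a diffeomorphism of $B_{10}(p)$ onto its image. Moreover, for $x\in B_{10}(p)$ and $r\le1$ there are matrices $T_{x,r}$ such that $|T_{x,1}-I|\le\eps$ and
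\begin{equation}\label{e:transf}
T_{x,r}v\ \text{ is an $(n,\eps)$-splitting map on }B_r(x),\qquad |T_{x,r}T_{x,2r}^{-1}-I|\le\eps .
\end{equation}

\section{Outline of the proof of Theorem \ref{t:regular}}\label{s:outline}

Up to a cutoff, we let the Gram matrix $G$ evolve by the heat equation. It increases, and its normalized velocity $A\ge0$ plays the role of the Ricci tensor at scale $\sqrt t$. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $A$. For a conformal chart on a surface times $\R^{n-2}$, the matrix $A$ is a multiple of a projection of rank two. We measure the failure of this by
\begin{equation}\label{e:cd}
\fc=\lambda_n\lambda_{n-2},\qquad \fd=\fc+(\lambda_n-\lambda_{n-1})^2 .
\end{equation}

In Section \ref{s:cons} we extend the scalar curvature to a function $R_t$ which is conserved up to a source term. The quadratic part of the source is at most $C\fc-\fd/4$. The higher order terms can be absorbed by the negative term. Thus $\int R+\iint\fd$ is bounded by $\iint\fc$ and the data at the top scale.

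In Section \ref{s:pinch} we bound $\iint\fc$ by a small multiple of $\int R+\iint\fd$. Read backwards, the conservation law shows that wherever $A$ concentrates, the curvature and the source term carry mass near $n-1$ independent points. Cone-splitting at these points bounds $\lambda_{n-2}$ by their entropy pinching. The pinching at each point has a small sum over all scales. The two estimates then close.

\section{The heat flow of the Gram matrix}\label{s:gram}

In Sections \ref{s:gram}--\ref{s:pinch}, $B_1(p)$ is $\kappa$-regular and $C$ depends only on $n$. A subscript, as in $C_\rho$, indicates dependence on an auxiliary parameter. Each such parameter is eventually a dimensional constant, and \emph{$\delta$ is always taken small depending on these parameters}.

\subsection{Basic estimates}
Let $\chi$ be a cutoff equal to $1$ on $B_8(p)$ and supported in $B_9(p)$. Put
\[
\nu^{ij}=2\cQ(v^i,v^j)=(\Delta+4\kappa)G^{ij},\qquad G_t=e^{4\kappa t}P_t(\chi G),\qquad t_0=\kappa^{1/n}.
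\]
Then $\nu\ge2\kappa G$, $\int_{B_9(p)}\tr\nu\le C\kappa$, and $\dot G_t=(\Delta+4\kappa)G_t$. With $e_k$ an orthonormal frame, set
\[
A=G_t^{-1/2}\dot G_tG_t^{-1/2},\qquad a=\tr A,\qquad \omega_k=G_t^{-1/2}(\nabla_{e_k}G_t)G_t^{-1/2}.
\]
A constant linear change of $v$ conjugates $A$ and $\omega_k$ by an orthogonal matrix.

\begin{lemma}\label{l:basic}
On $B_7(p)$, for $0<s\le t\le10t_0$,
\begin{gather}
\tfrac12P_t(\chi\nu)\le\dot G_t\le2P_t(\chi\nu),\label{e:b1}\\
A\ge\tfrac\kappa2I,\qquad ta\le\eps,\qquad|\omega|^2\le Ca,\label{e:b2}\\
G\le G_s\le G_t\le(t/s)^\eps G_s,\qquad|G_t-I|\le\eps\ \text{ if }t\ge t_0,\label{e:b3}\\
\int_{B_7(p)}a(\cdot,t)\le C\kappa(t_0/t)^\eps,\qquad a(\cdot,t_0)\le1.\label{e:b4}
\end{gather}
\end{lemma}

\begin{proof}
Let $T=T_{x,\sqrt t}$. By \eqref{e:transf}, $|TGT^*|\le C(1+d_x^2/t)^\eps$ on $B_9(p)$. For fixed $L$, the average of $|TGT^*-I|$ over $B_{L\sqrt t}(x)$ tends to $0$ with $\delta$. Now \eqref{e:heat} gives
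\[
|TG_t(x)T^*-I|+t|T\dot G_t(x)T^*|\le\eps.
\]
Hence $t|A|\le\eps$ and $G_t\ge ct^\eps I$.

Terms containing derivatives of $\chi$ contribute $O(e^{-c/t})$ on $B_7(p)$. Since $\kappa\ge(t/10)^n$, they are smaller than any fixed power of $\kappa t$. In particular they are negligible compared with $P_t(\chi\nu)\ge2\kappa P_t(\chi G)\ge c\kappa t^\eps I$. This gives \eqref{e:b1}, the bound $A\ge\frac\kappa2I$, and the first part of \eqref{e:b3}.

For $u=\xi\cdot v$, the gradient estimate for $P_t$ and the Schwarz inequality give
\[
|\nabla G_t(\xi,\xi)|\le C\,P_t(\chi|\nabla^2u|^2)^{1/2}P_t(\chi|\nabla u|^2)^{1/2}+Ce^{-c/t}|\xi|^2 .
\]
So $|\omega|^2\le Ca$. For $t\ge t_0$ we have $|P_t(\chi(G-I))|^2\le Ct^{-n/2}\kappa\le C\kappa^{1/2}$, which completes \eqref{e:b3}. Finally, \eqref{e:b4} follows from \eqref{e:b1}, \eqref{e:b3} and $\int\chi\tr\nu\le C\kappa$.
\end{proof}

\subsection{Normalization}
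Let $x\in B_4(p)$ and $T\le10t_0$. To \emph{normalize at $(x,T)$} is to rescale the metric so that $T=1$, and to change $v$ linearly so that $G_1(x)=I$. We continue to write $\kappa$ for the rescaled Ricci bound. We write $B_r=B_r(x)$, $\bar A=A(x,1)$ and $\bar a=\tr\bar A$, so that $\kappa\le\bar a\le\eps$.

The following facts hold for fixed $\sigma,\rho\in(0,\frac1{16}]$.

\begin{itemize}
\item[(N1)] For $0\le s\le\frac12$, we have $\int_{B_{10}}\dot G_s\le C\bar A$ as matrices, where $\dot G_0=\nu$. For $s>0$, also $\int_{B_{10}}a(\cdot,s)\le Cs^{-\eps}\bar a$.
\item[(N2)] On $B_{10}\times[\sigma,\frac12]$ and on $\{x\}\times[\sigma,1]$, we have $\dot G\le C_\sigma\bar A$ and $|G-I|\le C_\sigma\sqrt\eps$.
\item[(N3)] On $B_{10}\times[\sigma,\frac12]$, we have $|\nabla\dot G|\le C_\sigma\bar a$ and $|\nabla G_s|\le|\nabla G_{1/2}|+C_\sigma\bar a\le C\sqrt{\bar a}$.
\item[(N4)] As $\delta\to0$, $(M,x)$ converges to $\R^n$, and $v-v(x)$ converges to an isometry, locally uniformly and in $W^{1,2}_{\rm loc}$.
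\item[(N5)] For $y\in B_1$, with $k_y=\rho^{-n/2}e^{-d_y^2/5\rho}$, we have $\dot G_\rho(y)\le C\int_{B_2}k_y\,\nu+C\rho\bar A$.
\end{itemize}

Indeed, (N1) follows from \eqref{e:b1}, the semigroup property, the lower bound in \eqref{e:heat}, and \eqref{e:b3}. The Harnack inequality and Lemma \ref{l:basic} give (N2). The interior gradient estimate for $\dot G$, together with $|\omega|^2\le Ca$, gives (N3). Fact (N4) follows from \eqref{e:transf}. For (N5), note that $H_\rho(y,\cdot)\le C\rho H_1(x,\cdot)$ outside $B_2$.

\subsection{A Morrey estimate}
In harmonic coordinates, $\nu$ satisfies an approximate Bianchi identity. It yields a monotonicity inequality, as for the generalized varifolds of \cite{AS}.

\begin{lemma}\label{l:morrey}
Normalize at $(x,T)$ and fix $s\le\frac14$. Then $\int_{B_s(y)}\tr\nu\le Cs^{n-2}\bar a$ for $y\in B_3$.
\end{lemma}

\begin{proof}
Let $\sigma=s^n$. By (N2) we may change $v$ affinely, at the cost of a bounded factor, so that $v(y)=0$ and $G_\sigma(y)=I$. Put $X=G-I$. On $B_5(y)$ we have $0\le G\le G_\sigma\le2I$. By (N3) and (N1),
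\begin{equation}\label{e:X}
|X|^2\le C\bar a\,d_y^2+C|G_\sigma-G|,\qquad\int_{B_5(y)}|G_\sigma-G|\le C\sigma\bar a .
\end{equation}

Let $\psi\in C_c^\infty(B_3(0^n))$. All integrals below are over $B_5(y)$, with $\psi$ composed with $v$. Harmonicity of $v$ gives $\int G^{ij}\partial_i\psi=0$, and change of variables gives $\int\sqrt{\det G}\,\partial_j\psi=0$. Subtracting,
\[
\Big|\int\big(X^{ij}-\tfrac12\tr X\,\delta^{ij}\big)\partial_i\psi\Big|\le C\int|X|^2|D\psi| .
\]
Also $\int\nu^{ij}\psi=\int X^{ij}G^{kl}\partial_k\partial_l\psi+4\kappa\int G^{ij}\psi$. Let $Z$ be a vector field with compact support in $B_3(0^n)$. Use the second relation with $\psi=\partial_iZ^j$ and the first with $\psi=\partial_k\partial_kZ^j$. We obtain
\[
\Big|\int\big(\tfrac12\tr\nu\,\delta^{ij}-\nu^{ij}\big)\partial_iZ^j\Big|\le C\int\big(|X|^2|D^3Z|+\kappa|DZ|\big).
\]

Take $Z=(|v|^2+s^2)^{1-n/2}v$ on $|v|\le2$, cut off in $2\le|v|\le3$. Since $\nu\ge0$, the integrand on the left is at least $\frac{n-2}2s^2(|v|^2+s^2)^{-n/2}\tr\nu$ where $|v|\le2$. The rest of the left side is $O(\bar a)$ by (N1). By (N4) we may assume $||v|-d_y|\le s$. Since $|D^3Z|\le C(|v|+s)^{-n}$, \eqref{e:X} bounds the right side by $C\bar a$.
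\end{proof}

Cover $B_2$ by balls of radius $\sqrt\rho$ and use (N5). This gives $a(x,\rho)\le C\rho^{-1}\bar a$. Fix $\rho$ with $C\le\rho^{-1/4}$, iterate, and use (N2) at intermediate times. In the original scale,
\begin{equation}\label{e:quasi}
a(x,s)\le C(t/s)^{5/4}a(x,t)\qquad(x\in B_4(p),\ s\le t\le10t_0).
\end{equation}

\subsection{The entropy is controlled by $a$}
The next proof uses the relation between Nash entropy and Fisher information, as in \cite{Ba,Ge}.

\begin{lemma}\label{l:nash}
For $x\in B_4(p)$ and $t\le5t_0$, we have $-N_t(x)\le Ct\,a(x,2t)$. In particular, $\theta_{2t_0}\le C\eps$ on $B_4(p)$.
\end{lemma}

\begin{proof}
Differentiating in the base point $y$ gives
\[
(\partial_s-\Delta)(-N_s)=\frac n{2s}-\mathcal I,\qquad \mathcal I(y)=\int|\nabla_y\log H_s(y,\cdot)|^2H_s(y,\cdot).
\]
Let $y\in B_6(p)$, $F=\chi\,(v-v(y))$ and $\Sigma=P_s(F\otimes F)(y)$. Bessel's inequality in $L^2(H_s(y,\cdot))$ gives $\mathcal I\ge(\Sigma^{-1})_{ij}\langle\nabla P_sF^i,\nabla P_sF^j\rangle$ at $y$.

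Up to errors $O(e^{-c/s})$, we have $\nabla P_sF=\nabla v$ at $y$, and $\Sigma=2\int_0^sP_\sigma(\chi G)(y)\,d\sigma\le2sG_s(y)$. Hence on $B_6(p)$,
\[
(\partial_s-\Delta)(-N_s)\le\frac1{2s}\tr\big(G_s^{-1}(G_s-G)\big)+\kappa\le\frac1{2s}\int_0^sa(\cdot,\sigma)\,d\sigma+\kappa .
\]
Let $\psi$ be a cutoff equal to $1$ on $B_5(p)$ and supported in $B_6(p)$. Since $|N_s|\le C$, Duhamel's formula for $\psi N$ gives
\[
-N_t(x)\le\int_0^t\frac1{2s}\int_0^sP_{t-s}\big(\psi\,a(\cdot,\sigma)\big)(x)\,d\sigma\,ds+C\kappa t .
\]

By \eqref{e:b3} and $|\omega|^2\le C\eps/t$, we have $G_\sigma(y)\ge c\big(\sigma/(t+d(x,y)^2)\big)^\eps G_t(x)$. For $u\le t$, \eqref{e:heat} gives $(1+d^2/t)^\eps H_u\le CH_{2u}$. Using \eqref{e:b1} and \eqref{e:quasi}, we find for $u=t-s$
\[
P_u\big(\psi\,a(\cdot,\sigma)\big)(x)\le C\Big(\frac t\sigma\Big)^\eps a(x,2u+\sigma)\le C\Big(\frac t\sigma\Big)^\eps\Big(\frac t{u+\sigma}\Big)^{5/4}a(x,2t).
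\]
The double integral is thus at most $Ct\,a(x,2t)$, and $\kappa\le a$. The last assertion follows from \eqref{e:thN} and \eqref{e:b2}.
\end{proof}

\section{The conservation law}\label{s:cons}

\subsection{Scalar curvature at scale $\sqrt t$}
For symmetric matrices put $b(X,Y)=\tr X\tr Y-2\langle X,Y\rangle$. On the product of the space of positive matrices with $\R^n$, consider the $n$-form
\[
\boldsymbol\Omega=(\det G)^{-1/2}\sum_{i,j}(dG\,G^{-1}\wedge dG)^{ij}\wedge\iota_{\partial_j}\iota_{\partial_i}(dv^1\wedge\dots\wedge dv^n).
\]
It is invariant under $(G,v)\mapsto(TGT^*,Tv+v')$ for $\det T>0$. Orient $B_7(p)$ by $v$, write the pullback of $\boldsymbol\Omega$ by $(G_t,v)$ as $\Omega_t\,d\Vol$, and define
\[
R_t=\tfrac12\Delta\log\det G_t+\tfrac18\sum_kb(\omega_k,\omega_k)-\tfrac12\Omega_t .
\]
The next lemma is a variant of Einstein's first order Lagrangian in harmonic gauge.

\begin{lemma}\label{l:R0}
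$R_0=R$.
\end{lemma}

\begin{proof}
Arrange that $G=I$ at the given point. Put $e_i=\nabla v^i$, $\Gamma_{ijk}=\nabla^2v^i(e_j,e_k)$, $h_k=\Gamma_{iik}$ and $J=\Gamma_{ijk}\Gamma_{jik}$, summing over repeated indices. Then $(\omega_k)_{ij}=\Gamma_{ijk}+\Gamma_{jik}$, so $|\omega|^2=2|\Gamma|^2+2J$. By Bochner's formula,
\[
\tfrac12\Delta\log\det G=R+|\Gamma|^2-\tfrac12|\omega|^2=R-J.
\]
Using $\Gamma_{ijj}=0$, we compute
\[
\sum_kb(\omega_k,\omega_k)=4|h|^2-4|\Gamma|^2-4J,\qquad \Omega_0=\sum_{i,j}[\omega_i,\omega_j]_{ij}=|h|^2-|\Gamma|^2-3J .
\]
Hence $\frac18\sum b(\omega_k,\omega_k)-\frac12\Omega_0=J$.
\end{proof}

Let $B=\sum_k\omega_k^2$. Then $\Delta\log\det G_t=a-4n\kappa-|\omega|^2$. Where $G_t=I$ we have $|\nabla v^i|\le1$ by \eqref{e:b3}, so $|\Omega_t|\le C|\omega|^2$. Consequently
\begin{equation}\label{e:Rt}
|R_t-\tfrac12a|\le C(\kappa+|\omega|^2)\le Ca .
\end{equation}

\begin{proposition}\label{p:cons}
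There are a vector field $Y$ and a function $\Xi$ such that $\partial_tR_t=\frac12\Delta a+\dv Y-S$, where
\[
S=\tfrac14b(A,A)-(n-2)\kappa a-\tfrac14b(A,B)+\Xi,
\]
$|Y|\le Ca|\omega|$, and $|\Xi|\le C\sum_{k,l}|A\wedge\omega_k\wedge\omega_l|$. The wedge is taken in the third exterior power of the space of symmetric matrices.
\end{proposition}

\begin{proof}
First, $\partial_t\log\det G_t=a$. Next, $\sum b(\omega_k,\omega_k)=|\nabla\log\det G_t|^2-2|\omega|^2$. Here $|\omega|^2$ is the energy density of $G_t$ as a map into the symmetric space of positive matrices. The normalized tension field of this map is $\mathcal T=A-4\kappa I-B$, and $\tr\mathcal T=\Delta\log\det G_t$. The first variation formula gives
\[
\partial_t\sum_kb(\omega_k,\omega_k)=2\dv\Big(\sum_kb(A,\omega_k)e_k\Big)-2b(A,\mathcal T).
\]
Note that $b(A,I)=(n-2)a$.

Finally, pull $\boldsymbol\Omega$ back by $(y,t)\mapsto(G_t(y),v(y))$. By Cartan's formula,
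\[
\partial_t\Omega_t\,d\Vol=d\,\iota_{\partial_t}\boldsymbol\Omega+\iota_{\partial_t}d\boldsymbol\Omega
\]
on each time slice. By invariance we may compute where $G_t=I$. Since $\partial_tv=0$, we have $|\iota_{\partial_t}\boldsymbol\Omega|\le Ca|\omega|$. The form $d\boldsymbol\Omega$ has degree $3$ in $dG$ and degree $n-2$ in $dv$. Thus $\iota_{\partial_t}d\boldsymbol\Omega$ is a sum, with bounded coefficients, of alternating trilinear expressions in $A,\omega_k,\omega_l$.
\end{proof}

By Lemma \ref{l:R0}, for every cutoff $\psi$ supported in $B_7(p)$,
\begin{equation}\label{e:cons}
\int\psi R=\int\psi R_t+\int_0^t\!\!\int\Big(\psi S-\tfrac12a\Delta\psi+\langle Y,\nabla\psi\rangle\Big).
\end{equation}

\subsection{The source term}
Let $\Pi$ be an orthogonal projection of $\R^n$ of rank two. For a symmetric matrix $X$ put
\[
|X|_\Pi=\dist(X,\R\Pi),\qquad \tau_\Pi(X)=\tr((I-\Pi)X).
\]
For $X\ge0$ we have $|X-\Pi X\Pi|^2\le C\tr X\,\tau_\Pi(X)$. By Weyl's inequality, the two eigenvalues of $\Pi X\Pi$ on the range of $\Pi$ differ from the top two eigenvalues of $X$ by at most $|X-\Pi X\Pi|$. With $\fd$ as in \eqref{e:cd}, it follows that
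\begin{equation}\label{e:lin}
|X|_\Pi^2\le C\big(\fd(X)+\tr X\,\tau_\Pi(X)\big).
\end{equation}

Normalize at $(x,T)$. Let $\sg$ and $\sg_\Pi$ be the suprema of $|\nabla G|$ and $|\nabla G|_\Pi$ over the set
\[
\{(x,1)\}\cup\big(B_1\times\{\tfrac12\}\big).
\]
Define
\[
\fw(x,1)=\min_\Pi\big(\bar a\,\sg_\Pi^2+\tau_\Pi(\bar A)\,\sg^2\big).
\]
In the original scale, this defines a function $\fw(x,T)$ which scales like $a^2$. By (N3), $\fw\le Ca^2$.

\begin{lemma}\label{l:S}
$|S|\le C(\fd+\fw)$ and $S\le-\frac18\fd+C\fc+C\fw$.
\end{lemma}

\begin{proof}
We have $b(A,A)=-(\lambda_n-\lambda_{n-1})^2+O(\fc)$, and $\kappa a\le C\fc$ by \eqref{e:b2}.

Let $\Pi$ realize the minimum defining $\fw$, and write $\omega_k=\alpha_k\Pi+\omega_k'$ with $\omega_k'\perp\Pi$. In $b(A,B)=\langle aI-2A,\sum\omega_k^2\rangle$ we use
\[
\langle aI-2A,\Pi\rangle=2\tau_\Pi(A),\qquad|(aI-2A)\Pi|\le C|A|_\Pi .
\]
In $\Xi$ we use that a wedge with two factors $\Pi$ vanishes. This gives
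\[
|b(A,B)|+|\Xi|\le C\big(\tau_\Pi(A)|\omega|^2+a|\omega|_\Pi^2+|A|_\Pi|\omega|\,|\omega|_\Pi\big).
\]
By \eqref{e:lin} and $|\omega|^2\le Ca$, the right side is at most $C(\fw+\sqrt{\fd\fw})$. Both claims follow.
\end{proof}

\subsection{Absorbing the higher order terms}
Fix a cutoff $\phi$ equal to $1$ on $B_2(p)$ and supported in $B_3(p)$. Write $\|F\|=\int_0^{t_0}\!\int\phi F$.

Let $F$ be one of $\fc,\fd,\fw$. Then $\|F\|<\infty$, since $G$ is smooth and nondegenerate. Also $F\le Ca/t$, so by \eqref{e:b4}
\begin{equation}\label{e:crude}
\int_0^{t_0}\sqrt t\int_{B_4(p)}F\le C\kappa,\qquad\int_{\rho t_0}^{t_0}\int_{B_4(p)}F\le C_\rho\kappa .
\end{equation}

We will twice integrate an inequality stated in normalized form. This means that we return to the original scale, multiply by $\inf_{B_{3\sqrt T}(x)}\phi$, and integrate in $dx\,dT$ over $T\le t_0$. By Fubini's theorem, \eqref{e:crude}, and the Lipschitz bound for $\phi$:
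\begin{equation}\label{e:int}
\begin{split}
&F(x,1)\ \text{ integrates to at most }\|F\|,\\
&\textstyle\int_{B_{1/2}}F(\cdot,\rho)\ \text{ integrates to a number between }c\rho^{-1}\|F\|-C_\rho\kappa\text{ and }C\rho^{-1}\|F\| .
\end{split}
\end{equation}

\begin{proposition}\label{p:w}
$\|\fw\|\le C\eps\|\fd\|+C\kappa$.
\end{proposition}

\begin{proof}
Normalize at $(x,T)$ and let $\rho\le\frac1{16}$. We will show that
\begin{equation}\label{e:wstep}
\int_{B_{1/2}}\fw(\cdot,\rho)\le C\fw(x,1)+C_\rho\eps\,\fd^*,
\end{equation}
where
\[
\fd^*=\fd(x,1)+\int_{1/2}^1\fd(x,s)\,ds+\int_{\rho/4}^{1/2}\int_{B_1}\fd .
\]
Integration then gives $\|\fw\|\le C\rho\|\fw\|+C_\rho\eps\|\fd\|+C_\rho\kappa$, and it suffices to fix $\rho$ small.

\emph{Step 1: choice of $\Pi$.} There is a $\Pi$ such that, with $\bar\tau=\tau_\Pi(\bar A)$,
\begin{equation}\label{e:Pi}
\bar a\,\sg_\Pi^2+\bar\tau\sg^2\le C\fw(x,1),\qquad\bar a\bar\tau\le C\fd(x,1).
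\end{equation}
Let $\Pi_1$ be a minimizer. If $\lambda_{n-1}(\bar A)\le\frac12\lambda_n(\bar A)$, then $\bar a^2\le C\fd(x,1)$ and we take $\Pi=\Pi_1$. Otherwise, let $\Pi$ be the projection onto the top two eigenvectors of $\bar A$. Then $\bar\tau\le\tau_{\Pi_1}(\bar A)$ and $\bar a\bar\tau\le C\fc(x,1)$. Moreover $\bar a|\Pi-\Pi_1|^2\le C\tau_{\Pi_1}(\bar A)$ and $\sg_\Pi\le\sg_{\Pi_1}+C\sg|\Pi-\Pi_1|$. This gives \eqref{e:Pi}.

\emph{Step 2: change of normalization.} Let $e=|G-I|_\Pi$, where $G$ now stands for $G_s(y)$. In the regions of (N2), $G$ is close to $I$ and $G^{-1/2}=I+\alpha\Pi+O(e)$ with $\alpha$ small. Thus for $\tilde X=G^{-1/2}XG^{-1/2}$,
\begin{equation}\label{e:ren}
\begin{gathered}
|\tilde X|_\Pi\le C(|X|_\Pi+e|X|),\qquad|X|_\Pi\le C(|\tilde X|_\Pi+e|X|),\\
\tau_\Pi(\tilde X)\le2\tau_\Pi(X)+Ce^2|X|\quad\text{if }X\ge0 .
\end{gathered}
\end{equation}
By (N2), $|\dot G|\le C_\rho\bar a$ and $\tau_\Pi(\dot G)\le C_\rho\bar\tau$ on $B_1\times[\frac\rho4,\frac12]$ and on $\{x\}\times[\frac12,1]$. Apply \eqref{e:lin} to $A(y,s)$ and use \eqref{e:Pi}, \eqref{e:ren}. On these sets we get
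\[
|\dot G|_\Pi(y,s)\le C_\rho\big(\sqrt{\fd(y,s)}+\sqrt{\fd(x,1)}+\bar a\,e(y,s)\big).
\]

\emph{Step 3: propagation.} We have $e(x,1)=0$, $|\partial_se|\le|\dot G|_\Pi$, and $e(y,\frac12)\le e(x,\frac12)+\sg_\Pi$ for $y\in B_1$. Apply Gronwall's lemma along $\{x\}\times[\frac12,1]$, and then along each $\{y\}\times[\frac\rho4,\frac12]$. This gives
\[
\int_{\rho/4}^{1/2}\int_{B_1}|\dot G|_\Pi^2\le C_\rho\ell^2,\qquad\text{where }\ell^2:=\fd^*+\bar a^2\sg_\Pi^2 .
\]
The component of $\dot G$ orthogonal to the constant matrix $\Pi$ solves $\partial_t=\Delta+4\kappa$. Interior estimates therefore give $|\dot G|_\Pi+|\nabla\dot G|_\Pi\le C_\rho\ell$ on $B_{3/4}\times[\frac\rho2,\frac12]$. Integrating in time from $\frac12$, we get on the same set
\[
e+|\nabla G|_\Pi\le2\sg_\Pi+C_\rho\ell,\qquad|\nabla G|\le\sg+C_\rho\bar a\le1 .
\]

For $y\in B_{1/2}$, use $\Pi$ as a competitor in the definition of $\fw(y,\rho)$. By \eqref{e:ren},
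\[
\fw(y,\rho)\le C\tr\dot G_\rho(y)\,(\sg_\Pi^2+C_\rho\ell^2)+C\tau_\Pi(\dot G_\rho(y))\,(\sg^2+C_\rho\bar a^2).
\]
By (N1), the integrals of $\tr\dot G_\rho$ and $\tau_\Pi(\dot G_\rho)$ over $B_{1/2}$ are at most $C\bar a$ and $C\bar\tau$, with $C$ independent of $\rho$. Now \eqref{e:Pi} and $\bar a\le\eps$ give \eqref{e:wstep}.
\end{proof}

We can now define the function in Theorem \ref{t:regular}. On $B_4(p)$ put
\[
m=|R|+\kappa+\int_0^{t_0}(\fd+\fw)\,dt .
\]
Since $\Ric\ge-\kappa$, we have $|\Ric|\le Cm$ and $|R|\le R+2n\kappa$.

Use \eqref{e:cons} with $\psi=\phi$ and $t=t_0$. By \eqref{e:Rt}, \eqref{e:b4} and $|Y|\le Ca/\sqrt t$, all terms on the right except the one with $S$ are $O(\kappa)$. Lemma \ref{l:S} and Proposition \ref{p:w} then give
\begin{equation}\label{e:half}
\int\phi\,m\le C\|\fc\|+C\kappa .
\end{equation}

\section{Entropy pinching and the proof of Theorem \ref{t:regular}}\label{s:pinch}

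Throughout this section we normalize at $(x,T)$ with $x\in B_3(p)$ and $T\le t_0$, and $\rho\le\frac1{16}$. The function $m$ is rescaled like a curvature.

\subsection{Concentration forces mass}

\begin{lemma}\label{l:lower}
There is $s=s(n,\rho)>0$ such that for $y\in B_1$ and every affine subspace $\Lambda\subset\R^n$ of dimension $n-3$,
\[
a(y,\rho)\le C_\rho\int_{B_3\cap\{\dist(v,\Lambda)>s\}}m+C\sup_{B_3}|\nabla G_{1/2}|^2+C\rho\bar a .
\]
\end{lemma}

\begin{proof}
Let $s\le\rho$ and cover $B_2$ by balls $B_s(y_i)$, $y_i\in B_2$, with the $B_{s/5}(y_i)$ disjoint. Then $\sum_is^n\sup_{B_s(y_i)}k_y\le C$. We estimate the integral in (N5) ball by ball.

By (N4), at most $Cs^{3-n}$ indices have $\dist(v(y_i),\Lambda)\le10s$. By Lemma \ref{l:morrey}, they contribute at most $C\rho^{-n/2}s\bar a$. Fix $s$ so that this is at most $\rho\bar a$.

For any other index, $\dist(v,\Lambda)>s$ on $B_{4s}(y_i)$. Let $\psi$ be a cutoff equal to $1$ on $B_{2s}(y_i)$ and supported in $B_{4s}(y_i)$, and let $\sigma\le s^2$. By \eqref{e:cons}, Lemma \ref{l:S}, (N1) and $|Y|\le Ca/\sqrt t$,
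\[
\int\psi R_\sigma\le C\int\psi\,m+C_s\sigma^{1/4}\bar a .
\]
By \eqref{e:b1} and \eqref{e:heat},
\[
\int\psi\,a(\cdot,\sigma)\ge c\int(P_\sigma\psi)\,\chi\tr\nu\ge c\int_{B_s(y_i)}\tr\nu .
\]
Combine these with \eqref{e:Rt}, (N3) and $\kappa\le m$. We obtain
\[
\int_{B_s(y_i)}\tr\nu\le C\int_{B_{4s}(y_i)}m+Cs^n\sup_{B_3}|\nabla G_{1/2}|^2+C_\sigma\bar a^2+C_s\sigma^{1/4}\bar a .
\]
Choose $\sigma$, and then $\delta$, so that the last two terms are at most $\rho s^n\bar a$. Summing over $i$ proves the lemma.
\end{proof}

\subsection{Hessian decay}
For a harmonic function $u$ on $B_5$, define its \emph{linear part} $\xi(u)\in\R^n$ by
\[
\int_{B_3}\langle\nabla(u-\xi(u)\cdot v),\nabla v^i\rangle=0\qquad(1\le i\le n).
\]

\begin{lemma}\label{l:decay}
For $y\in B_1$ and $\xi=\xi(u)$, we have $\dot G_\rho(y)(\xi,\xi)\le C\bar A(\xi,\xi)+C_\rho\int_{B_5}\cQ(u)$.
\end{lemma}

\begin{proof}
The harmonic function $w=\xi\cdot v-u$ has no linear part. We claim that any such function satisfies
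\begin{equation}\label{e:two}
\int_{B_2}k_y\,\cQ(w)\le C\int_{B_3}|\nabla w|^2\le C'\int_{B_4}|\nabla^2w|^2 .
\end{equation}
For both inequalities we argue along a sequence with $\delta\to0$, and use (N4). Normalize so that $\int_{B_3}|\nabla w|^2=1$ and $w(x)=0$. Then $w$ subconverges in $W^{1,2}_{\rm loc}(B_3)$ to a Euclidean harmonic function $w_\infty$.

For $\psi\in C_c^\infty(B_3(0^n))$, composed with $v-v(x)$, Bochner's formula gives
\[
\int\psi\,\cQ(w)=\int|\nabla w|^2\big(\tfrac12G^{kl}\partial_k\partial_l\psi+2\kappa\psi\big)\longrightarrow\int\psi\,|\nabla^2w_\infty|^2 .
\]
So the nonnegative measures $\cQ(w)\,d\Vol$ converge to a measure with density at most $C(n)$ on $B_{5/2}$. Since $\int k_y\le C$, the first inequality holds for $\delta$ small depending on $\rho$.

Suppose the second fails, so that $\int_{B_4}|\nabla^2w|^2\to0$. By the Kato and Poincar\'e inequalities, $|\nabla w|$ converges in $L^2(B_4)$ to a nonzero constant. The convergence of $w$ then holds in $W^{1,2}_{\rm loc}(B_4)$, and $|\nabla w_\infty|$ is a nonzero constant. Hence $w_\infty$ is affine and nonconstant. This contradicts $\xi(w)=0$.

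By (N1), $\int_{B_4}|\nabla^2w|^2\le C\bar A(\xi,\xi)+2\int_{B_5}\cQ(u)$. Now insert $\nu(\xi,\xi)\le4\cQ(w)+4\cQ(u)$ and \eqref{e:two} into (N5).
\end{proof}

\subsection{The estimate for $\fc$}

\begin{proposition}\label{p:c}
For $0<\eta\le\frac18$,
\[
\int_{B_{1/2}}\fc(\cdot,\rho)\le C\eta\int_{B_{1/2}}\fd(\cdot,\rho)+C\eta^{-1}\fc(x,1)+C_\rho\int_{B_3}\cE_1\,m .
\]
\end{proposition}

\begin{proof}
Let $\bar\lambda=\lambda_{n-2}(\bar A)$, and let $L$ be spanned by the lowest $n-2$ eigenvectors of $\bar A$. For $y\in B_{1/2}$ put $q=\dot G_\rho(y)$. Let $q_1\le\dots\le q_n$ be its eigenvalues and $\tau(y)=\tr(q|_L)$. By (N2), the $q_i$ agree with the eigenvalues of $A(y,\rho)$ up to a factor $2$. By the min-max principle and (N1),
\begin{equation}\label{e:avg}
q_{n-2}\le\tau,\qquad\int_{B_{1/2}}\tau\le C\bar\lambda,\qquad\int_{B_{1/2}}q_n\le C\bar a .
\end{equation}
Let $K_0=K_0(n)$ be large. There are three cases.

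\emph{Case 1: $q_{n-1}\le\eta q_n$.} Then $\fc(y,\rho)\le C\eta\,\fd(y,\rho)$.

\emph{Case 2: $\eta q_n<q_{n-1}\le K_0\bar a$.} Then $\fc(y,\rho)\le C\eta^{-1}\bar a\,\tau(y)$.

\emph{Case 3: $q_{n-1}>\max(\eta q_n,K_0\bar a)$.} Since $|\nabla G_{1/2}|^2\le C\bar a$ and $K_0$ is large, Lemma \ref{l:lower} gives
\[
\int_{B_3\cap\{\dist(v,\Lambda)>s\}}m\ge C_\rho^{-1}\bar a\qquad\text{for every }\Lambda .
\]
Put $\cE_*=\bar a^{-1}\int_{B_3}\cE_1m$. By Chebyshev's inequality we can choose successively $z_0,\dots,z_{n-2}\in B_3$ with $\cE_1(z_i)\le C_\rho\cE_*$, such that $v(z_i)$ has distance more than $s$ from the affine span of the preceding $v(z_j)$.

Take $h_{z_i}$ from Lemma \ref{l:cone}, and note that $\cE_1(z_i)\le C\eps$ by Lemma \ref{l:nash}. The functions $u_i=h_{z_0}-h_{z_i}$ are harmonic on $B_5$ and satisfy $\int_{B_5}\cQ(u_i)\le C_\rho\cE_*$. By (N4), $\xi(u_i)-(v(z_i)-v(z_0))\to0$ as $\delta\to0$. So the $\xi(u_i)$ span a subspace $L'$ of dimension $n-2$, and every unit vector $\xi\in L'$ is a combination of them with coefficients at most $C_\rho$. By Lemma \ref{l:decay},
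\begin{equation}\label{e:q}
q(\xi,\xi)\le C\bar\lambda+C\bar a\,|\xi^\perp|^2+C_\rho\cE_*,
\end{equation}
where $\xi^\perp$ is the component of $\xi$ orthogonal to $L$.

If $\xi^\perp\ne0$, the trace of $q$ on $L\oplus\R\xi^\perp$ is at least $q_{n-1}$. Therefore
\[
q_{n-1}|\xi^\perp|^2\le\tau+q(\xi^\perp,\xi^\perp)\le3\tau+2q(\xi,\xi).
\]
Insert this in \eqref{e:q}. Since $\bar a/q_{n-1}\le1/K_0$, the term $q(\xi,\xi)$ can be absorbed. By the min-max principle,
\[
q_{n-2}\le C\bar\lambda+C\frac{\bar a}{q_{n-1}}\tau+C_\rho\cE_* .
\]
Multiplying by $q_n\le q_{n-1}/\eta$ gives
\[
\fc(y,\rho)\le Cq_n\bar\lambda+C\eta^{-1}\bar a\tau+C_\rho q_n\cE_* .
\]

Integrate the three cases over $B_{1/2}$, using \eqref{e:avg} and $\bar a\bar\lambda\le n\,\fc(x,1)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:regular}}
\emph{The integral bound.} By Lemma \ref{l:nash}, $\int_0^{t_0}\cE_T\,dT/T\le\theta_{2t_0}\le C\eps$ at every point of $B_4(p)$. Integrating Proposition \ref{p:c} as in \eqref{e:int}, we get
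\[
\|\fc\|\le C\eta\|\fd\|+C\rho\eta^{-1}\|\fc\|+C_\rho\eps\int\phi\,m+C_\rho\kappa .
\]
Recall that $\|\fd\|\le\int\phi\,m<\infty$. Choose $\eta$, then $\rho$, then $\delta$ small. Together with \eqref{e:half}, this yields $\int\phi\,m\le C\kappa$.

\emph{A pointwise bound for $a$.} We claim that for $x\in B_1(p)$ and $t\le t_0$,
\begin{equation}\label{e:max}
a(x,t)\le C\big(1+\sM_{\sqrt t}(m|_{B_2(p)})(x)\big).
\end{equation}
The proof splits the scales as in Hedberg's inequality. Let $\lambda=\max_{[t,t_0]}a(x,\cdot)$ be attained at $t_1$. If $t_1\ge\rho t_0$, then $\lambda\le C_\rho$ by (N2) and \eqref{e:b4}.

Otherwise put $T=t_1/\rho$ and $t_2=\min(t_0,\sqrt\eps/\lambda)$. Since $t_1\lambda\le\eps$, we have $T\le t_2$. Moreover $\int_T^{t_2}a(x,s)\,ds\le\sqrt\eps$, so the matrices $G_s(x)$, $T\le s\le t_2$, are all comparable. Change $v$ so that $G_T(x)=I$, without rescaling the metric. Apply (N3) at $(x,2s)$ and at $(x,t_2)$. On $B_{3\sqrt T}(x)$, for $T/2\le s\le t_2/2$, this gives
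\[
|\nabla\dot G_s|\le Cs^{-1/2}\lambda,\qquad|\nabla G_{t_2/2}|^2\le Ca(x,t_2)\le C(1+\sqrt\eps\lambda).
\]
Integrating in $s$, we get $|\nabla G_{T/2}|^2\le C(1+\sqrt\eps\lambda)$ there. Now Lemma \ref{l:lower} at $(x,T)$ gives
\[
\lambda\le C_\rho T^{-n/2}\int_{B_{3\sqrt T}(x)}m+C(1+\sqrt\eps\lambda)+C\rho\lambda .
\]
For $\rho$ and then $\delta$ small, \eqref{e:max} follows.

\emph{The volume deficit.} By \eqref{e:DN} and Lemma \ref{l:nash}, $\cD(x,r)\le Cr^2a(x,2r^2)$ when $2r^2\le t_0$. In that range \eqref{e:max} gives the assertion.

If $t_0<2r^2\le\delta^{1/n}$, regard $B_1(p)$ as $\kappa'$-regular with $\kappa'=(2r^2)^n$. The same inequality and the bound $a(\cdot,t_0)\le1$ of \eqref{e:b4}, both for $\kappa'$, give $\cD(x,r)\le Cr^2$. For larger $r$ this bound is trivial. \qed

\section{Neck regions}\label{s:neck}

On a neck, cone-splitting provides $n-1$ functions whose energy is linear in the pinching. We must construct one more, in the angular direction. We first bound the Ricci curvature in that direction, and then integrate the angular $1$-form.

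\subsection{A Poincar\'e lemma}

\begin{lemma}\label{l:poinc}
Let $B_1(p)$ be $\delta$-regular and let $\alpha$ be a smooth $1$-form on $B_4(p)$. There is a function $\vartheta$ with $\int_{B_1(p)}|\alpha-d\vartheta|^2\le C\int_{B_3(p)}|d\alpha|^2$. If $d^*\alpha=0$, then $\vartheta$ can be taken harmonic on $B_1(p)$.
\end{lemma}

\begin{proof}
By \eqref{e:b4}, for $s\le t_0$ the subset of $B_3(p)$ where $\int_0^sa\,dt>1$ has volume at most $Cs^{1-\eps}$. Outside it, $G\ge e^{-1}G_s\ge cs^\eps I$. Hence $\int_{B_3(p)}|G^{-1}|^k\le C$ for any prescribed $k=k(n)$, if $\delta$ is small. Also $G\le2I$.

Since $v$ is a diffeomorphism close to an isometry, there is a Euclidean ball between $v(B_1(p))$ and $v(B_3(p))$. On it, the Sobolev--Poincar\'e inequality for forms \cite{IL} gives $\vartheta$ with
\[
\|\alpha-d\vartheta\|_{L^{2n/(n-1)}}\le C\|d\alpha\|_{L^{2n/(n+1)}}
\]
in the Euclidean metric. The left exponent is larger than $2$ and the right one is smaller. H\"older's inequality and the bounds on $G^{\pm1}$ therefore convert both sides to $L^2$ norms for $g$. If $d^*\alpha=0$, replacing $\vartheta$ by the harmonic function with the same boundary values does not increase the norm.
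\end{proof}

\subsection{Proof of Theorem \ref{t:neck}}
Constants now depend on $n,v_0$. Rescale so that $d=1$, and let $\kappa$ be the rescaled Ricci bound. The limit in $(*)$ is Euclidean on a ball of definite size about $y$. So there is $c_1<\frac1{50}$ such that, for $\delta'$ small, $B_{c_1}(y)$ and $B_{c}(y)$ are $\delta$-regular, where $c=c_1/1000$.

Assume now that $Kr_z\le d\le r_a/K$, and put
\[
\cE=\kappa+\int_{B_1(z)}\cE_1\,d\mu_a .
\]
We may assume that $\cE$ is as small as we like, since otherwise $\delta\le C\cE$. Below, $o(1)$ refers to $\delta',\cE\to0$.

\medskip
\emph{Step 1: the cone and splitting functions.} By $(*)$ and \eqref{e:ahl}, the centers in $B_1(z)$ that lie within $\alpha$ of an $(n-3)$-dimensional affine subspace of the axis have measure at most $C\alpha$. This holds once $K\ge2/\alpha$ and $\delta'$ is small. Fix $\alpha=\alpha(n)$ so that this is at most half of $\mu_a(B_1(z))$. We can then choose successively centers $z_0,\dots,z_{n-2}\in B_1(z)$, uniformly independent in the axis, with $\cE_1(z_i)\le C\cE$.

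Let $h=h_{z_0}$, and let $u=(u^1,\dots,u^{n-2})$ consist of the harmonic functions $h_{z_0}-h_{z_i}$. By Lemma \ref{l:cone}, $u$ is $o(1)$-close to a uniformly nondegenerate affine coordinate system on $\R^{n-2}$. Apply a bounded affine map to $u$, and add a constant to $h$, so that the functions
\[
\Gamma^{ij}=\langle\nabla u^i,\nabla u^j\rangle-\delta^{ij},\qquad\Gamma^i=\langle\nabla u^i,\nabla h\rangle-u^i,\qquad\Gamma^0=|\nabla h|^2-2h
\]
have mean zero on $B_{10}(z_0)$. Then $u$ is $o(1)$-close to orthonormal coordinates centered at $z_0$. The function $\varrho=h-\frac12|u|^2$ is $o(1)$-close to half the squared distance from the axis. The gradients of $u$ and $h$ are bounded.

Put $E=|\nabla^2u|+|\nabla^2h-g|+|\Gamma|$. We have $|\nabla\Gamma|\le C(|\nabla^2u|+|\nabla^2h-g|)$. By Bochner's formula, $|\Delta\Gamma|\le C(\sum\cQ(u^i)+\cQ_*(h)+\kappa)$. With the Poincar\'e inequality, we conclude that
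\begin{equation}\label{e:E}
\int_{B_{10}(z_0)}\Big(E^2+|\Delta\Gamma|+\sum_i\cQ(u^i)+\cQ_*(h)\Big)\le C\cE .
\end{equation}
Define also
\begin{align*}
\gamma^{ij}&=\Gamma^{ij},\qquad\gamma=\gamma^{ii},\qquad\gamma^i=\langle\nabla u^i,\nabla\varrho\rangle=\Gamma^i-u^j\Gamma^{ij},\\
\gamma^0&=|\nabla\varrho|^2-2\varrho=\Gamma^0-2u^i\Gamma^i+u^iu^j\Gamma^{ij}.
\end{align*}
Then $\Delta\varrho=2-\gamma$.

\medskip
\emph{Step 2: equations on the quotient.} For a function $F$ on $B_{10}(z_0)$, let $[F]$ be the pushforward of $F\,d\Vol$ by $(u,\varrho)$. We regard it as a distribution on $\mathcal O=\{|u|<3,\ -1<\varrho<3\}$. It vanishes where $\varrho<-\frac12$. Test functions on $\mathcal O$ pull back to compactly supported functions.

We omit the brackets around the $\gamma$'s and $\Gamma$'s. We write $\sigma=[1]$, a prime for $\partial_\varrho$, and
\[
D=\partial_i\partial_i,\qquad\Delta_0=D+\partial_\varrho\,2\varrho\,\partial_\varrho,\qquad U=\partial_i\partial_j\gamma^{ij},\qquad V=\partial_i\gamma^i .
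\]
Two distributions are related by $\equiv$ if their values on each fixed test function $\psi$ differ by at most $C_\psi\cE$.

Integrating $\dv(\psi\nabla u^i)$ and $\dv(\psi\nabla\varrho)$ gives the exact identities
\begin{equation}\label{e:exact}
\partial_i\sigma+\partial_j\gamma^{ij}+(\gamma^i)'=0,\qquad2\varrho\sigma'+V+(\gamma^0)'+\gamma=0 .
\end{equation}
Since $\Delta(\psi(u,\varrho))=\Delta_0\psi+O(|\Gamma|)$, \eqref{e:E} shows that $\Delta_0\Gamma\equiv0$ for every component of $\Gamma$. By the Leibniz rule,
\begin{equation}\label{e:approx}
\Delta_0\gamma\equiv0,\qquad\Delta_0V\equiv-2U,\qquad\Delta_0\gamma^0\equiv-4V-2\gamma .
\end{equation}

Apply $D$ to the second identity in \eqref{e:exact}. The first identity gives $D\sigma=-U-V'$, and \eqref{e:approx} eliminates $DV$, $D\gamma^0$ and $D\gamma$. The result is
\begin{multline*}
0\equiv-2\varrho(U'+V'')-(2\varrho V')'-2U\\
-(2\varrho(\gamma^0)')''-4V'-2\gamma'-(2\varrho\gamma')'=-2\mathcal R',
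\end{multline*}
where
\[
\mathcal R:=\varrho U+2\varrho V'+V+(\varrho(\gamma^0)')'+(\varrho\gamma)' .
\]
On $\{\varrho\ge-\frac34\}$, every test function is the $\varrho$-derivative of a test function. Since $\mathcal R$ vanishes where $\varrho<-\frac12$, it follows that
\begin{equation}\label{e:R}
\mathcal R\equiv0 .
\end{equation}
This is the step that uses the validity of \eqref{e:E} across the axis.

\medskip
\emph{Step 3: the angular Ricci curvature.} We now work where $\varrho>\frac1{100}$, and put $r=\sqrt{2\varrho}$. Let $f^\lambda$ run over $u^1,\dots,u^{n-2},r$, and write $\langle\nabla f^\lambda,\nabla f^\mu\rangle=\delta^{\lambda\mu}+\gamma^{\lambda\mu}$. Thus $\gamma^{ir}=\gamma^i/r$, $\gamma^{rr}=\gamma^0/r^2$, and the trace is $\hat\gamma=\gamma+\gamma^0/2\varrho$.

Let $W$ be the vector field dual to $du^1\wedge\dots\wedge du^{n-2}\wedge dr$. It is defined up to sign, is divergence free, and is orthogonal to all $\nabla f^\lambda$. Also $|W|^2=\det(\delta+\gamma^{\lambda\mu})$. We have
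\begin{equation}\label{e:W}
\begin{gathered}
\Delta r=\frac{1-\hat\gamma}r,\qquad\nabla^2r=\frac1rW^\flat\otimes W^\flat+O(E),\\
\nabla_XW=-\frac1r\langle X,W\rangle\nabla r+O(E)|X| .
\end{gathered}
\end{equation}
The last relation follows by differentiating $\langle W,\nabla f^\lambda\rangle=0$ and $|W|^2$. Such expansions need only be checked where $|\Gamma|$ is small, because elsewhere $E$ is bounded below and they hold trivially.

Write $\nabla_\lambda$ for differentiation along $\nabla f^\lambda$. The map $X\mapsto\langle X,W\rangle\nabla r$ has square zero. So \eqref{e:W} gives
\[
\tr\big((\nabla W)^2\big)=-\frac1r\nabla_r|W|^2+O(E^2)=-\frac1r\nabla_r\hat\gamma+O(E^2).
\]
Next we take the trace of $\nabla^2f^\lambda$, and use that $\nabla^2f^\lambda(\nabla f^\mu,\nabla f^{\mu'})=O(E)$. This gives
\[
\nabla^2f^\lambda(W,W)=(1+\hat\gamma)\Delta f^\lambda-\nabla_\mu\gamma^{\lambda\mu}+\tfrac12\nabla_\lambda\hat\gamma+O(E^2).
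\]

Let $F$ be a combination of the $\Gamma$'s with coefficients smooth in $(u,\varrho)$. Integration by parts gives $[\nabla_iF]\equiv\partial_i[F]$ and $[\nabla_rF]\equiv r[F]'$. Since $\nabla^2\varrho(W,W)=r\nabla^2r(W,W)$, we get
\begin{align*}
[\nabla^2u^i(W,W)]&\equiv-\partial_j\gamma^{ij}-(\gamma^i)'+\gamma^i/2\varrho+\tfrac12\partial_i\hat\gamma,\\
[\nabla^2\varrho(W,W)]&\equiv\sigma-V-(\gamma^0)'+\gamma^0/\varrho+\varrho\hat\gamma',\\
[\tr((\nabla W)^2)]&\equiv-\hat\gamma' .
\end{align*}

As $\dv W=0$, we have $\Ric(W,W)=\dv(\nabla_WW)-\tr((\nabla W)^2)$. Also $\langle\nabla_WW,\nabla f\rangle=-\nabla^2f(W,W)$ for $f=u^i,\varrho$. Using \eqref{e:exact} to eliminate $\sigma'$, we find
\begin{align*}
[\Ric(W,W)]&=-\partial_i[\nabla^2u^i(W,W)]-[\nabla^2\varrho(W,W)]'-[\tr((\nabla W)^2)]\\
&\equiv U+2V'+(\gamma^0)''+\gamma'+\frac\gamma{2\varrho}+\frac{\gamma^0}{2\varrho^2}-\frac12\Delta_0\hat\gamma .
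\end{align*}
By \eqref{e:approx},
\[
\Delta_0\hat\gamma\equiv-\frac{2V+\gamma+2(\gamma^0)'}\varrho+\frac{\gamma^0}{\varrho^2}.
\]
Hence $[\Ric(W,W)]\equiv\mathcal R/\varrho$, and this is $\equiv0$ by \eqref{e:R}. Test against a fixed function $\psi\ge0$ which equals $1$ on $\{|u|\le\frac52,\ \frac1{50}\le\varrho\le2\}$. We obtain
\begin{equation}\label{e:RicW}
\int_{B_{1/5}(y)}(\Ric+2\kappa g)(W,W)\le C\cE .
\end{equation}

\medskip
\emph{Step 4: the chart.} Fix the sign of $W$ on $B_{4c_1}(y)$, which is orientable, and let $\alpha=W^\flat/r$. Then $d^*\alpha=0$, and by \eqref{e:W}
\[
\nabla\alpha=-\frac1r(dr\otimes\alpha+\alpha\otimes dr)+O(E).
\]
In particular $d\alpha=O(E)$. Lemma \ref{l:poinc} gives a harmonic function $\vartheta$ on $B_{c_1}(y)$ such that $\zeta=d\vartheta-\alpha$ satisfies $\int|\zeta|^2\le C\cE$. On $B_{c_1/2}(y)$ we have $|\nabla\vartheta|\le C$, and by \eqref{e:boch}
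\[
\int_{B_{c_1/2}(y)}|\nabla\zeta|^2+(\Ric+2\kappa g)(\zeta,\zeta)\le C\cE .
\]

Put $w=re^{i\vartheta}$. Then $dw=e^{i\vartheta}(dr+iW^\flat+ir\zeta)$, and
\[
e^{-i\vartheta}\nabla^2w=\nabla^2r-r\,d\vartheta\otimes d\vartheta+i\big(r\nabla^2\vartheta+dr\otimes d\vartheta+d\vartheta\otimes dr\big)=O(E+|\zeta|+|\nabla\zeta|).
\]
The Gram matrix of $(u,\operatorname{Re}w,\operatorname{Im}w)$ is $I+O(E+|\zeta|)$. By \eqref{e:E} and \eqref{e:RicW}, each component of this map has $\int_{B_{c_1/2}(y)}\cQ\le C\cE$.

Replace $w$ by the harmonic function with the same boundary values on $B_{c_1/2}(y)$. By \eqref{e:repl} and the interior gradient estimate, we obtain a harmonic map $v$ with
\[
\int_{B_{20c}(y)}\Big(|G-I|^2+\sum_i\cQ(v^i)\Big)\le C\cE .
\]
Since $\kappa\le\cE$, the ball $B_c(y)$ is $C\cE$-regular. This proves Theorem \ref{t:neck}, and with it Theorems \ref{t:L1}, \ref{t:measure} and \ref{t:strata}. \qed

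\end{document}
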